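\documentclass[a4paper]{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bi}{\mathbf{i}}

\title{Spectral Expansions of Overconvergent Hilbert Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

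\begin{document}
\maketitle

\begin{abstract}
In 1995 Gouv\^ea and Mazur asked whether an overconvergent modular form is the sum of its expansion in $U_p$-eigenforms. We prove that this is so for quaternionic Hilbert modular forms of any integer weight, at any totally split prime $p\ge 5$, when the expansion is summed over the eigenforms with partial slopes at most $p^m$ and $m\to\infty$. The same holds for the separated overconvergent cohomology of $\mathrm{GL}_2$ over any number field. The proof constructs slope decompositions for the noncompact operators $U_{\pp}$.
\end{abstract}

\section{Introduction}

The operator $U_p:\sum a(n)q^n\mapsto\sum a(pn)q^n$ has been central to the study of congruences since the work of Watson \cite{Watson} and Atkin \cite{Atkin} on the partition function. In modern terms, it is a compact operator on the Banach spaces of overconvergent modular forms \cite{Katz}. Serre's theory \cite{Serre} therefore attaches to a form $f$ a component in each generalized eigenspace of finite slope, that is, with nonzero eigenvalue. Compactness does not imply that these components add up to $f$, or even that one of them is nonzero. Gouv\^ea and Mazur \cite{GM} asked whether they do, and Loeffler \cite{Loeffler} settled the first case:

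\begin{theorem}
Let $p=2$ and $5/12<w<7/12$. The space of $w$-overconvergent cusp forms of weight 0 and tame level 1 has an orthonormal basis of finite slope eigenforms.
\end{theorem}

Loeffler conjectured convergence for every $p$ and $1/(p+1)<w<p/(p+1)$. Recently Wang \cite{Wang} proved, for $p\ge5$, that the finite slope subspaces have dense span in suitable spaces of overconvergent elliptic modular forms. He also proved that a subsequence of the partial sums converges after a fixed power of the operator has been applied. His method compares the Fredholm determinant with an upper bound that is sharp up to a linear error.

Our subject is the same question for Hilbert modular forms, where we know of no previous result. A new difficulty appears here. When $p$ splits, $U_p$ is a product of partial operators $U_{\pp}$, and these are not compact. They have no Fredholm determinant, and Serre's theory does not give them slope decompositions. We will show that slope decompositions nevertheless exist at the slopes $p^m$, and that the projectors are uniformly bounded.

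Our method rests on one determinant. We evaluate it by counting the zeros that are forced at classical weights and comparing the total with a bound for the degree. This mechanism comes from the ghost conjecture of Bergdall and Pollack \cite{BP} and the work of Liu, Truong, Xiao, and Zhao \cite{LTXZ} on it; see also \cite{LWX}. Wang also works at slopes that are powers of $p$, and studies a truncated local matrix for this purpose \cite[Appendix A]{Wang}. Our projectors are modeled on Hida's ordinary projector \cite{Hida}.

Fix a prime $p\ge5$ and a finite extension $L/\Qp$, with ring of integers $\cO$, uniformizer $\varpi$, and valuation normalized by $\val(p)=1$. Let $F$ be a number field and $B$ a quaternion algebra over $F$, possibly $M_2(F)$. Write $\Gamma=B^\times$, and let $\widehat B^\times$ be its group of finite adelic points. Let $S$ be a set of $d\ge1$ primes $\pp\mid p$ with $F_{\pp}=\Qp$ and $B_{\pp}=M_2(\Qp)$. Let $I\subset\mathrm{GL}_2(\Zp)$ consist of the matrices that are upper triangular modulo $p$, and fix a compact open subgroup $K=K^S\times I^S$ of $\widehat B^\times$.

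For each $\pp\in S$ we fix an integer $\kappa=\kappa_{\pp}$ (the weight is $\kappa+2$), a continuous character $\nu=\nu_{\pp}:\Qp^\times\to\cO^\times$ with $\nu(p)=1$, and a number $r=r_{\pp}\in\val(L^\times)$ with $0<r<1$.

\begin{definition}
Let $\cA_{\pp}$ be the space of series $f=\sum_{i\ge0} c_iz^i$ over $L$ with $\val(c_i)-ri\to\infty$, with the norm $\max_i|c_i|p^{ri}$. A nonsingular matrix $\gamma\in M_2(\Zp)$ with $p\mid\gamma_{21}$ and $p\nmid\gamma_{22}$ acts on the right by
\begin{align*}
(f|\gamma)(z)=\nu(\det\gamma)\,(\gamma_{21}z+\gamma_{22})^{\kappa}\,f\left(\frac{\gamma_{11}z+\gamma_{12}}{\gamma_{21}z+\gamma_{22}}\right).
\end{align*}
Let $W$ be the completed tensor product of the $\cA_{\pp}$, and let $W^\circ$ be its unit ball.
\end{definition}

The interval $0<r<1$ plays the part of Loeffler's interval for $w$.

\begin{definition}
For a right $K$-module $X$, let $M(X)$ be the module of functions $\phi:\widehat B^\times\to X$ with $\phi(gk)=\phi(g)|k$ for all $k\in K$. The group $\Gamma$ acts on it by left translation. With $\eta=\left(\begin{smallmatrix}p&0\\0&1\end{smallmatrix}\right)$ placed at $\pp$, define $U_{\pp}$ on $M(W^\circ)$ by
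\begin{align}
(U_{\pp}\phi)(g)=\sum_{\delta\in I\backslash I\eta I}\phi(g\delta^{-1})|\delta.\label{defU}
\end{align}
Finally, let $\cS=M(W^\circ)^{\Gamma}[1/p]$, with the supremum norm.
\end{definition}

Suppose that $F$ is totally real, $B$ is totally definite, and $S$ contains every prime above $p$. Then $\cS$ consists of Buzzard's overconvergent Hilbert modular forms \cite{Buzzard} that converge on the polydisc $|z_{\pp}|\le p^{r_{\pp}}$.

For example, over a real quadratic field a form is a finite tuple of power series in $z_1,z_2$. The operator $U_{\pp_1}$ improves convergence in $z_1$ only, and $U_{\pp_2}$ in $z_2$ only. Their product improves both, and is compact.

In general $U_p=\prod U_{\pp}$ is compact on $\cS$. Decomposing its generalized eigenspaces under the commuting operators $U_{\pp}$, we attach to each $f\in\cS$ a component $f_\lambda$ for every system $\lambda=(\lambda_{\pp})$ of nonzero eigenvalues in $\overline{L}$.

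\begin{theorem}\label{hilbert}
Let $F$ be totally real, let $p\ge5$ split completely in $F$, and let $B$ be totally definite and split above $p$. Let $S$ be the set of all primes above $p$. Then every $f\in\cS$ satisfies
\begin{align*}
f=\lim_{m\to\infty}\ \sum_{\val(\lambda_{\pp})\le p^m\text{ for all }\pp}f_\lambda
\end{align*}
in the norm of $\cS$. In particular, the finite slope generalized eigenforms span a dense subspace.
\end{theorem}

The proof is completed in Section 5. In Section 2 we replace $\cS$ by cohomology in any degree, over any number field. In Section 3 we state a stronger theorem in that setting, and reduce $U_{\pp}$ to a single matrix $G$ that depends only on $p$ and $\kappa$. In Section 4 we construct a lattice adapted to the slope $p^m$, assuming three facts about a truncation of $G$. Those facts are proved in Section 6.

We should say what is not proved. We obtain convergence only for the cutoffs $p^m$. We do not treat $p=2,3$, or overconvergence at primes with $F_{\pp}\ne\Qp$. Our spaces are quaternionic or cohomological, so we make no claim about Loeffler's conjecture for Katz's spaces. On the other hand, the tame level, the integer weights, and the degree of $F$ are arbitrary.

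\section{Overconvergent Cohomology}

From now on $F$, $B$, and $S$ are arbitrary, subject to the conditions given before Definition 1. We also allow two changes in $W$.

First, we may tensor $W$ with a finite free $\cO$-module carrying a continuous right action of $K^S$. This permits classical weights at the primes above $p$ outside $S$.

Second, we may replace any factor $\cA_{\pp}$ by the space of distributions $\cD_{\pp}$. This is the closed span of the coefficient functionals $f\mapsto c_i$ in the dual of $\cA_{\pp}$. The group $I$ acts by $(\psi|k)(f)=\psi(f|k^{-1})$, and (\ref{defU}) is replaced by its transpose,
\begin{align}
(U_{\pp}\phi)(g)(f)=\sum_{\delta\in I\eta I/I}\phi(g\delta)(f|\delta).\label{defUt}
\end{align}
We say that the $i$th coefficient functional, like $z^i$, has degree $i$.

Let $g_1,\dots,g_h$ represent the finite set $\Gamma\backslash\widehat B^\times/K$, and put $\Gamma_j=\Gamma\cap g_jKg_j^{-1}$. For a right $K$-module $X$, Shapiro's lemma gives
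\begin{align*}
H^n(X):=H^n(\Gamma,M(X))=\bigoplus_{j=1}^h H^n(\Gamma_j,X).
\end{align*}
The arithmetic groups $\Gamma_j$ are of type $\mathrm{FP}_\infty$ \cite{BS}. Hence $H^n(X)$ is finite when $X$ is finite, and $H^n$ commutes with direct sums and increasing unions \cite[Chapter VIII]{Brown}. These are the only global facts that we will need.

\begin{definition}
Fix $n\ge0$. Give $H^n(W^\circ)[1/p]$ the seminorm whose unit ball is the image of $H^n(W^\circ)$, and let $\cH$ be its separated completion.
\end{definition}

Thus $\cH$ is the separated form of overconvergent cohomology, in the sense of \cite{AS} and \cite{Hansen}, for our Banach modules. The operators $U_{\pp}$ commute and have norm at most 1 on $\cH$. For $n=0$ and $W$ as in Definition 1, we have $\cH=\cS$.

\section{Setup for the Proof}

\subsection{$e_{\pp,m}$}

Throughout, we write
\begin{align*}
Q=p^m,\qquad P=p^{m-1},
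\end{align*}
and we take $m$ large enough that
\begin{align}
P\ge|\kappa_{\pp}+1|\quad\text{and}\quad r_{\pp}P\ge4\qquad\text{for all }\pp\in S.\label{large}
\end{align}
Theorem \ref{hilbert} will follow from the next result.

\begin{theorem}\label{main}
For each $\pp\in S$ there is a bounded idempotent $e_{\pp,m}$ on $\cH$ that commutes with every bounded operator commuting with $U_{\pp}$. These idempotents have the following properties.
\begin{enumerate}
\item On the image of $e_{\pp,m}$, the operator $p^{-Q}U_{\pp}$ has a power-bounded inverse. On the kernel, it is topologically nilpotent.
\item The product $e_m=\prod_{\pp\in S}e_{\pp,m}$ has finite rank.
\item Each $e_{\pp,m}$ and $e_m$ has norm at most $p^d$. For every $f\in\cH$, both $e_{\pp,m}f$ and $e_mf$ tend to $f$ as $m\to\infty$.
\end{enumerate}
\end{theorem}

The idempotents will be given by
\begin{align*}
e_{\pp,m}=\lim_{j\to\infty}\left(U_{\pp}(U_{\pp}-\xi)^{-1}\right)^{j!},
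\end{align*}
for a sufficiently general $\xi$ of valuation $Q$. We therefore need to control the resolvent of $U_{\pp}$ at such a point.

\subsection{The $U_{\pp}$-Operator}

Fix $\pp\in S$. Let $\tau_0,\dots,\tau_p\in\mathrm{SL}_2(\Zp)$ represent $I\backslash\mathrm{GL}_2(\Zp)$, and put
\begin{align*}
s=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad \omega=s\eta,\qquad \sigma^{ab}=\tau_a\tau_b^{-1}s\quad(0\le a,b\le p).
\end{align*}
The element $\omega$ normalizes $I$. If $a\ne b$, then $\tau_a\tau_b^{-1}\notin I$, so the lower right entry of $\sigma^{ab}$ is a unit.

\begin{definition}
Let $G$ be the matrix with rows $(b,i)$ and columns $(a,l)$, where $0\le a,b\le p$ and $i,l\ge0$, whose entry is 0 if $a=b$, and is
\begin{align}
[z^i]\,(\sigma_{11}z+\sigma_{12})^l(\sigma_{21}z+\sigma_{22})^{\kappa-l},\qquad\sigma=\sigma^{ab},\label{defG}
\end{align}
if $a\neq b$. We call $i$ and $l$ the degrees of the row and the column.
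\end{definition}

All entries of $G$ lie in $\Zp$. Let $K'$ be obtained from $K$ by replacing the factor $I$ at $\pp$ with $\mathrm{GL}_2(\Zp)$, and let $g$ run over representatives of $\widehat B^\times/K'$. The elements $g\tau_a^{-1}$ represent $\widehat B^\times/K$, and so do the elements $g\tau_b^{-1}\omega$. For any $X$ we thus have two isomorphisms $M(X)\to\prod_gX^{p+1}$, namely
\begin{align*}
\inn(\phi)=\big(\phi(g\tau_a^{-1})\big)_{g,a},\qquad \out(\phi)=\big(\phi(g\tau_b^{-1}\omega)\big)_{g,b}.
\end{align*}

\begin{lemma}\label{local}
Suppose that the factor of $W$ at $\pp$ is $\cA_{\pp}$. Then $\out(U_{\pp}\phi)$ is obtained from $\inn(\phi)$ by applying, for each $g$, the matrix $\big(p^iG_{(b,i),(a,l)}\big)$ to that factor. For $\cD_{\pp}$ the same holds with the transposed matrix, and with $\inn$ and $\out$ exchanged.
\end{lemma}

\begin{proof}
By the Bruhat decomposition, $I\eta I=Is^{-1}I\omega=(\mathrm{GL}_2(\Zp)\smallsetminus I)\,\omega$. Consider the matrices $\tau_a\tau_b^{-1}\omega=\sigma^{ab}\eta$ with $a\ne b$. For fixed $b$ they represent $I\backslash I\eta I$, and for fixed $a$ they represent $I\eta I/I$. The first fact and (\ref{defU}) give
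\begin{align*}
(U_{\pp}\phi)(g\tau_b^{-1}\omega)=\sum_{a\ne b}\phi(g\tau_a^{-1})|\sigma^{ab}\eta.
\end{align*}
Since $\nu(p)=1$, the coefficient of $z^i$ in $z^l|\sigma^{ab}\eta$ is $p^i$ times (\ref{defG}). The second fact and (\ref{defUt}) give the transposed formula.
\end{proof}

For $\cD_{\pp}$ we now exchange the names $\inn$ and $\out$, so that both cases can be treated together.

\section{Lattice Structure}

\subsection{$\Omega$}

We alter the unit ball by one power of $p$, beginning in degree $Q$. Put
\begin{align*}
w_i=\begin{cases}ri,&i<Q,\\ ri-1,&i\ge Q,\end{cases}\qquad\qquad\rho=\frac12\min(r,1-r).
\end{align*}

\begin{definition}
The adapted basis of $\cA_{\pp}$ consists of the monomials $z^i$, multiplied by scalars of valuation $w_i$. The adapted basis of $\cD_{\pp}$ is $p^{-1}$ times the dual basis. Let $\Omega\subset W$ be the completed tensor product of the lattices with these bases, together with the finite free factor of Section 2.
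\end{definition}

We have
\begin{align}
W^\circ\subseteq\Omega\subseteq p^{-d}W^\circ.\label{compare}
\end{align}
Passing from the monomials to the adapted basis of $\cA_{\pp}$ adds $w_l-w_i$ to the valuation of a matrix entry with row degree $i$ and column degree $l$.

\begin{lemma}\label{iwahori}
In the adapted basis, the $(i,l)$ entry of any $\gamma\in I$ has valuation at least $\rho|i-l|$. Hence $\Omega$ is $K$-stable, and the decomposition by degrees
\begin{align}
\Omega/\varpi=\bigoplus_{\bi\in\mathbb{Z}_{\ge0}^S}\overline\Omega_{\bi}\label{graded}
\end{align}
is $K$-equivariant. The finite $K$-module $\overline\Omega_{\bi}$ depends only on $\bi$ modulo $p-1$.
\end{lemma}

\begin{proof}
By transposition it is enough to treat $\cA_{\pp}$. In the monomial basis, the entry is $\nu(\det\gamma)$ times
\begin{align*}
[z^i]\,(\gamma_{11}z+\gamma_{12})^l(\gamma_{21}z+\gamma_{22})^{\kappa-l}\equiv\binom li\gamma_{11}^i\gamma_{12}^{l-i}\gamma_{22}^{\kappa-l}\pmod p,
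\end{align*}
where the right side is 0 if $i>l$. In that case the left side is divisible by $p^{i-l}$, because $p\mid\gamma_{21}$. The bound follows unless $i<Q\le l$, when $w_l-w_i=r(l-i)-1$.

In this last case, if $l-i\ge Q$, then (\ref{large}) gives $r(l-i)-1\ge\rho(l-i)$. If $l-i<Q$, then $p$ divides $\binom li$, since $(1+x)^l\equiv(1+x^Q)(1+x)^{l-Q}\pmod p$. This proves the bound. Modulo $\varpi$ the matrix is diagonal, with entries $\nu(\det\gamma)\gamma_{11}^i\gamma_{22}^{\kappa-i}$.
\end{proof}

\subsection{Truncation}

We use the subscript $-$ for degrees less than $Q$, and $+$ for degrees at least $Q$. Thus $G$ has four blocks, and $G_{--}$ is a square matrix of size $(p+1)Q$.

\begin{theorem}\label{trunc}
The matrix $G_{--}$ is invertible. With $Y=G_{--}^{-1}G_{-+}$, we have the following.
\begin{enumerate}
\item The entries of $G_{--}^{-1}$ lie in $p^{-1}\Zp$.
\item The entries of $Y$ with column degree less than $Q+P$ lie in $\Zp$.
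\item If in addition the row degree is at least $Q-P$, they lie in $p\Zp$.
\end{enumerate}
\end{theorem}

We prove this in Section 6.

\subsection{Lemmas}

Let $V$ be the matrix of $p^{-Q}U_{\pp}$ given by Lemma \ref{local}. Its block $V_{--}$ is invertible, so the equation $v=Vu$ is equivalent to
\begin{align}
\begin{pmatrix}u_-\\v_+\end{pmatrix}=Z\begin{pmatrix}v_-\\u_+\end{pmatrix},\qquad
Z=\begin{pmatrix}V_{--}^{-1}&-V_{--}^{-1}V_{-+}\\[2pt] V_{+-}V_{--}^{-1}&V_{++}-V_{+-}V_{--}^{-1}V_{-+}\end{pmatrix}.\label{defZ}
\end{align}
Although $V$ has very large entries, we will see that $Z$ is integral. Write $\langle i\rangle$ for the distance from $i$ to the set $\{Q-1,Q\}$.

\begin{lemma}\label{Zbound}
In the adapted basis, an entry of $Z$ with row degree $i$ and column degree $l$ has valuation at least $\rho(\langle i\rangle+\langle l\rangle)$. In the blocks $Z_{-+}$ and $Z_{+-}$, it has valuation at least $\rho(\langle i\rangle+\langle l\rangle+1)$.
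\end{lemma}

\begin{proof}
Transposing $V$ transposes $Z$, up to the signs of two blocks. So we may treat $\cA_{\pp}$ only. Then $V=CG$ in the monomial basis, where $C$ is diagonal with entries $p^{i-Q}$. In the two off-diagonal blocks we have $|i-l|=\langle i\rangle+\langle l\rangle+1$. We apply Theorem \ref{trunc} to each block.

For $Z_{--}=G_{--}^{-1}C_-^{-1}$, the valuation is at least
\begin{align*}
-1+(Q-l)+r(l-i)=r\langle i\rangle+(1-r)\langle l\rangle.
\end{align*}
For $Z_{+-}=C_+G_{+-}G_{--}^{-1}C_-^{-1}$, it is at least
\begin{align*}
(i-Q)-1+(Q-l)+r(l-i)+1=(1-r)(i-l).
\end{align*}
For $Z_{-+}=-Y$, it is $r(l-i)-1$ plus the valuation of the entry of $Y$. If $l-i\le P$, Part 3 applies and gives at least $r(l-i)$. Otherwise Part 1 gives at least $r(l-i)-2$, which is at least $\rho(l-i)$ by (\ref{large}).

For $Z_{++}=C_+(G_{++}-G_{+-}Y)$, Part 2 gives at least $(1-r)\langle i\rangle+r\langle l\rangle$ when $\langle l\rangle<P$. When $\langle l\rangle\ge P$, Part 1 gives a bound that is smaller by 1, and $r\langle l\rangle-1\ge\rho\langle l\rangle$.
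\end{proof}

The matrix $Z$ depends on coordinates, and need not commute with $\Gamma$. We therefore restate Lemma \ref{Zbound} in terms of the $\Gamma$-modules
\begin{align*}
\cM=M(\Omega),\qquad\cN=\{\phi\in\cM:\ p^{-Q}U_{\pp}\phi\in\cM\}
\end{align*}
and the $\Gamma$-equivariant maps $\alpha,\beta:\cN\to\cM$ given by
\begin{align*}
\alpha\phi=\phi,\qquad\beta\phi=p^{-Q}U_{\pp}\phi.
\end{align*}
Let $\pi_{\bi}$ be the projections on $\cM/\varpi=M(\Omega/\varpi)$ that come from (\ref{graded}). They commute with $\Gamma$.

\begin{lemma}\label{reduction}
The module $\cN$ is $\varpi$-adically complete and torsion-free. There is a $\Gamma$-equivariant isomorphism $\cN/\varpi\cong\cM/\varpi$ under which $\alpha$ and $\beta$ commute with every $\pi_{\bi}$. On the image of $\pi_{\bi}$ we then have
\begin{align*}
\beta=1\ \text{ if }i_{\pp}<Q,\qquad\alpha=1\ \text{ if }i_{\pp}\ge Q,\qquad\beta=0\ \text{ if }i_{\pp}>Q.
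\end{align*}
\end{lemma}

\begin{proof}
Define $\theta:\cN\to\prod_g\Omega^{p+1}$ by $\theta(\phi)=\out(\beta\phi)_-+\inn(\alpha\phi)_+$, where the subscripts refer to the degree at $\pp$. If $x=\theta(\phi)$, then Lemma \ref{local} and (\ref{defZ}) give
\begin{align}
\inn(\alpha\phi)=(Zx)_-+x_+,\qquad\out(\beta\phi)=x_-+(Zx)_+.\label{param}
\end{align}
Conversely, since $Z$ is integral, these formulas define an element of $\cN$ for every $x$. So $\theta$ is an isomorphism of $\cO$-modules, and the first statement follows.

By Lemma \ref{Zbound}, the only entries of $Z$ that can survive modulo $\varpi$ have $i=l=Q-1$ or $i=l=Q$. Hence both maps in (\ref{param}) preserve all degrees modulo $\varpi$.

Let $\pi_-$ and $\pi_+$ be the projections of $\cM/\varpi$ onto the degrees $i_{\pp}<Q$ and $i_{\pp}\ge Q$. Then
\begin{align*}
\pi_-\beta+\pi_+\alpha:\ \cN/\varpi\longrightarrow\cM/\varpi
\end{align*}
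is $\Gamma$-equivariant. It is the reduction of $\theta$, followed by $\out^{-1}$ on the minus part and $\inn^{-1}$ on the plus part. Both $\inn$ and $\out$ preserve degrees modulo $\varpi$, so this map is an isomorphism. The remaining statements can be read off from (\ref{param}).
\end{proof}

\begin{lemma}\label{approx}
Let $N\ge1$ and $D\ge0$ be integers with $\rho(Q-1-D)\ge N$. Suppose that, modulo $p^N\Omega$, every value of $\phi\in\cM$ has degree at most $D$ at $\pp$. Then there is a $u\in\cN$ with
\begin{align*}
\alpha u\equiv0,\qquad\beta u\equiv\phi\pmod{p^N\cM}.
\end{align*}
\end{lemma}

\begin{proof}
Let $x=\out(\phi)$ and $u=\theta^{-1}(x)$. Modulo $p^N$ we have $x_+\equiv0$, and $Zx\equiv0$ by Lemma \ref{Zbound}. Now apply (\ref{param}).
\end{proof}

\section{Main Theorem}

By Lemma \ref{iwahori}, there is an integer $\Delta\ge1$ that bounds the dimension of $H^j(\overline\Omega_{\bi})$ over $\cO/\varpi$, for all $\bi$ and all $j\le n+1$. Let $L'/L$ be unramified of degree $\Delta+1$, and let $\mu$ be a unit of $L'$ whose residue generates the residue field extension. We extend scalars to $L'$ without changing notation.

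\begin{theorem}\label{resolvent}
The map $\alpha-\mu\beta$ induces a bijection $H^n(\Gamma,\cN)\to H^n(\Gamma,\cM)$. It also induces a bijection on $H^n$ with coefficients reduced modulo $\varpi^N$, for every $N\ge1$.
\end{theorem}

\begin{proof}
By Lemma \ref{reduction} and (\ref{graded}), both $H^j(\Gamma,\cN/\varpi)$ and $H^j(\Gamma,\cM/\varpi)$ are identified with
\begin{align}
\bigoplus_{\bi}H^j(\overline\Omega_{\bi}).\label{sum}
\end{align}
The maps $\alpha$ and $\beta$ preserve each summand, and on each summand one of them is the identity. So for $j\le n+1$, the determinant of $\alpha-X\beta$ on a summand is a nonzero polynomial in $X$ of degree at most $\Delta$. Its coefficients lie in the residue field of $L$, so it does not vanish at the residue of $\mu$. Thus $\alpha-\mu\beta$ is bijective on (\ref{sum}) for $j\le n+1$.

Let $\mathcal{C}$ be the mapping cone of $\alpha-\mu\beta$ on the standard cochain complexes of $\Gamma$. We have shown that $H^j(\mathcal{C}/\varpi)=0$ for $j\le n$. The terms of $\mathcal{C}$ are torsion-free, so induction on $N$ gives $H^j(\mathcal{C}/\varpi^N)=0$. Moreover, any cocycle of $\mathcal{C}$ in degree $j\le n$ is a coboundary plus $\varpi$ times a cocycle. Iterating and using completeness, we find that $H^j(\mathcal{C})=0$. The cases $j=n-1$ and $j=n$ give the theorem.
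\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We give $\cH$ the norm defined by $H^n(\Omega)=H^n(\Gamma,\cM)$, and write $\cH^\circ$ for its unit ball. By (\ref{compare}), an operator of norm at most 1 for this norm has norm at most $p^d$ for the original one. Define endomorphisms of $H^n(\Omega)$ by
\begin{align*}
R=\alpha(\alpha-\mu\beta)^{-1},\qquad T=T_{\pp}=1-R=-\mu\beta(\alpha-\mu\beta)^{-1}.
\end{align*}
They act on $\cH$ with norm at most 1. Since $p^{Q+d}\cM\subseteq\cN$, the map $\alpha$ becomes an isomorphism when $p$ is inverted. With $\xi=p^Q/\mu$, we therefore have on $\cH$
\begin{align}
R=(1-\xi^{-1}U_{\pp})^{-1},\qquad T=U_{\pp}(U_{\pp}-\xi)^{-1}.\label{RT}
\end{align}

\textit{The idempotent.} The module $H^n(\Omega)/\varpi$ embeds in (\ref{sum}) for $j=n$, and it surjects onto $\cH^\circ/\varpi$. On (\ref{sum}), the operator $T$ preserves the summands, which have bounded dimension over a finite field. Hence some positive power of $T$ is idempotent on $\cH^\circ/\varpi$. It follows that $T$ generates a finite ring of endomorphisms of $\cH^\circ/\varpi^N$, for each $N$. So the powers $T^{j!}$ converge in operator norm to an idempotent $e=e_{\pp,m}$ of norm at most 1.

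\textit{Part 1.} On the image of $e$, the operator $T$ has the inverse $\lim T^{j!-1}$, of norm at most 1. By (\ref{RT}), $\xi^{-1}U_{\pp}$ then has the inverse $1-T^{-1}$, also of norm at most 1. On the kernel of $e$, the operator $T$ is topologically nilpotent. There $R=1-T$ is an invertible isometry, and $\xi^{-1}U_{\pp}=-TR^{-1}$ is topologically nilpotent.

Consequently, the kernel of $e$ is the set of $f$ with $(p^{-Q}U_{\pp})^jf\to0$. Its image is the set of $f$ that can be written as $(p^{-Q}U_{\pp})^jf_j$ for all $j$, with $(f_j)$ bounded. Both sets are stable under $\mathrm{Gal}(L'/L)$, so $e$ is defined over $L$. By (\ref{RT}), it commutes with every bounded operator that commutes with $U_{\pp}$.

\textit{Part 2.} The lattice $\Omega$ and the unit $\mu$ are the same for all $\pp\in S$. By Lemma \ref{reduction}, $T_{\pp}$ kills the summands of (\ref{sum}) with $i_{\pp}>Q$. So $\prod T_{\pp}$ has finite rank on (\ref{sum}), and hence on $\cH^\circ/\varpi$. There $e_m$ is a positive power of this product. Thus the direct summand $e_m\cH^\circ$ is finite modulo $\varpi$, and $e_m$ has finite rank.

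\textit{Part 3.} The norm bounds have been established. In view of them, it is enough to show that $e_{\pp,m}f\to f$ for $f\in H^n(W^\circ)$.

Fix $N\ge1$. As in the proof of Lemma \ref{iwahori}, the entries of $I$ in the orthonormal basis given by the degrees have valuation at least $\rho|i-l|$. So $W^\circ/p^N$ is an increasing union of finite $K$-submodules. The reduction of $f$ therefore comes from $H^n(X)$ for one such submodule $X$. After subtracting a coboundary, we may represent $f$ by a cocycle $c$ all of whose values lie in $X$ modulo $p^N$. The degrees occurring in $X$ are at most some $D$, which does not depend on $m$.

Let $m$ be so large that $\rho(Q-1-D)\ge N$. Applying Lemma \ref{approx} to each value of $c$ gives a cochain $u$, with values in $\cN$, such that $\alpha u\equiv0$ and $\beta u\equiv c$ modulo $p^N\cM$. Both $\alpha$ and $\beta$ send the values of the coboundary of $u$ into $p^N\cM$. By the definition of $\cN$, those values lie in $p^N\cN$. Thus $u$ defines a class in $H^n(\Gamma,\cN/p^N)$, and
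\begin{align*}
(\alpha-\mu\beta)(-\mu^{-1}u)\equiv c\pmod{p^N\cM}.
\end{align*}
By Theorem \ref{resolvent}, the class of $-\mu^{-1}u$ is the reduction of $(\alpha-\mu\beta)^{-1}f$. Applying $\alpha$, we see that $Rf$ reduces to 0 in $H^n(\Gamma,\cM/p^N)$. That is, $Rf\in p^NH^n(\Omega)$. Since $R$ is an isometry on the kernel of $e$,
\begin{align*}
\|(1-e)f\|=\|(1-e)Rf\|\le p^{-N}.
\end{align*}
In the original norm the bound is $p^{d-N}$, and $N$ was arbitrary.
\end{proof}

We can now identify the partial sums of the spectral expansion.

\begin{proof}[Proof of Theorem \ref{hilbert}]
By Parts 1 and 2 of Theorem \ref{main}, $e_m\cS$ is finite-dimensional, and each system of eigenvalues $\lambda$ on it has $\val(\lambda_{\pp})\le p^m$ for all $\pp$. Conversely, Part 1 shows that every $1-e_{\pp,m}$ kills the generalized eigenspace of such a system. Since $e_m$ commutes with the projections $f\mapsto f_\lambda$, the sum in Theorem \ref{hilbert} is $e_mf$. Part 3 completes the proof.
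\end{proof}

The same argument shows that, in general, $e_m\cH$ is the sum of the generalized eigenspaces whose partial slopes are all at most $p^m$. So finite slope classes are dense in $\cH$, for every number field and every cohomological degree.

It follows that the iterates of a nonzero class cannot satisfy a family of congruences whose exponent grows faster than linearly. For weakly holomorphic elliptic modular forms, a more precise statement of this kind is \cite[Theorem A]{Wang}.

\begin{corollary}
Let $U=\prod_{\pp\in S}U_{\pp}$. For every nonzero $f\in\cH$ there is a rational number $a\ge0$ such that
\begin{align*}
-\log_p\|U^jf\|=aj+O(1)\qquad\text{as }j\to\infty.
\end{align*}
\end{corollary}

\begin{proof}
For large $m$ we have $e_mf\ne0$. Let $a$ be the least slope of $U$ that occurs in $e_mf$. It does not increase with $m$, so we may assume that $a<p^m$. The estimate holds for $e_mf$ by the Jordan decomposition on $e_m\cH$. The remainder $f-e_mf$ is a sum of vectors, each killed by some $e_{\pp,m}$. By Part 1 of Theorem \ref{main}, its image under $U^j$ has norm $O(p^{-jp^m})$.
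\end{proof}

\section{The Truncated Matrix}

It remains to prove Theorem \ref{trunc}. This section is independent of $F$, $B$, and $K$. We use only that $|\kappa+1|\le P$ and $Q=pP\ge5P$.

\subsection{Preliminaries}

We let the weight vary. Define $G(t)$ by multiplying the power series in (\ref{defG}) by
\begin{align}
\left(\sigma_{22}^{\,p-1}\right)^{Pt}\left(1+\frac{\sigma_{21}}{\sigma_{22}}z\right)^{(p-1)Pt}\label{factor}
\end{align}
before taking the coefficient of $z^i$. We keep only the rows of degree $i<Q$, but all of the columns. For an integer $j$, the matrix $G(j)$ is given by (\ref{defG}) with $\kappa$ replaced by $\kappa+j(Q-P)$.

Write $i=i_0+Pi_1$ and $l=l_0+Pl_1$, with $0\le i_0,l_0<P$. For $a\ne b$ and $\sigma=\sigma^{ab}$, define elements of $\Fp$ by
\begin{align*}
x_{ab}=\sigma_{21}/\sigma_{22},\qquad y_{ab}=\sigma_{12}/\sigma_{22}.
\end{align*}
Let $\Theta_{ab}$ be the reduction modulo $p$ of the $P\times P$ matrix $\big(G_{(b,i_0),(a,l_0)}\big)$. We write $\Zp\langle t\rangle$ for the ring of power series over $\Zp$ whose coefficients tend to 0.

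\begin{lemma}\label{degree}
The entries of $G(t)$ lie in $\Zp\langle t\rangle$. Modulo $p$, the entry in row $(b,i)$ and column $(a,l)$ is a polynomial of degree at most $i_1$. Its coefficient of $t^{i_1}$ is $(-1)^{i_1}/i_1!$ times
\begin{align}
\Lambda_{(b,i),(a,l)}=x_{ab}^{\,i_1}\,y_{ab}^{\,l_1}\,(\Theta_{ab})_{i_0,l_0}.\label{lead}
\end{align}
Here $0^0=1$, and (\ref{lead}) is taken to be 0 when $a=b$.
\end{lemma}

\begin{proof}
The first factor of (\ref{factor}) lies in $1+p\Zp\langle t\rangle$. For the second, write $(1+x)^P=1+x^P+p\chi$, with $\chi\in x\mathbb{Z}[x]$. Modulo $x^Q$,
\begin{align*}
\frac{(x^P+p\chi)^j}{j!}\equiv\sum_{e=0}^{\min(j,p-1)}\frac{x^{Pe}}{e!}\cdot\frac{(p\chi)^{j-e}}{(j-e)!}.
\end{align*}
Each term is $p$-integral, and is divisible by $p$ unless $e=j$. Since $j!\binom{(p-1)t}{j}\in\mathbb{Z}[t]$, the binomial series shows that $(1+x)^{(p-1)Pt}$ has coefficients in $\Zp[t]$ modulo $x^Q$, and that
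\begin{align*}
(1+x)^{(p-1)Pt}\equiv\sum_{e=0}^{p-1}\binom{-t}{e}x^{Pe}\pmod{p,\ x^Q}.
\end{align*}
The entry in question is therefore congruent to
\begin{align*}
\sum_{e=0}^{i_1}\binom{-t}{e}x_{ab}^{\,e}\,G_{(b,i-Pe),(a,l)}.
\end{align*}
This gives the degree bound, and only $e=i_1$ contributes to $t^{i_1}$. Finally, in $\Fp[[z]]$ we have
\begin{align*}
\left(\frac{\sigma_{11}z+\sigma_{12}}{\sigma_{21}z+\sigma_{22}}\right)^P\equiv y_{ab}\pmod{z^P},
\end{align*}
so that $G_{(b,i_0),(a,l)}\equiv y_{ab}^{\,l_1}\,G_{(b,i_0),(a,l_0)}\pmod p$.
\end{proof}

Let $J_0$ be the set of columns of degree less than $Q$. By a neighbor of $J_0$ we mean a set obtained from it by removing one column of degree at least $Q-P$, and inserting one column whose degree lies in $[Q,Q+P)$. If $J$ is $J_0$ or a neighbor, we write $G_J(t)$ and $\Lambda_J$ for the square submatrices with these columns.

\begin{lemma}\label{vandermonde}
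The matrix $\Lambda_{J_0}$ is invertible. For every neighbor $J$, the matrix $\Lambda_J$ is singular.
\end{lemma}

\begin{proof}
Fix $b$. As $a\ne b$ varies, the cosets $I\sigma^{ab}$ are distinct. The bottom rows of the $\sigma^{ab}$ thus define distinct points of $\mathbb{P}^1(\Fp)$, and $x_{ab}$ takes each value in $\Fp$ once.

Now fix $a$. As $b\ne a$ varies, the cosets $\tau_a\tau_b^{-1}I$ are distinct. So the first columns of the matrices $\tau_a\tau_b^{-1}$ define distinct points of $\mathbb{P}^1(\Fp)$. Up to sign these are the second columns of the $\sigma^{ab}$, and $y_{ab}$ takes each value in $\Fp$ once.

Each $\Theta_{ab}$ is invertible. Indeed, as a map from polynomials of degree less than $P$ to $\Fp[z]/(z^P)$, it sends $(z-y_{ab})^e$ to a series of order exactly $e$.

By (\ref{lead}), $\Lambda_{J_0}$ is the composite of the following three maps on families of vectors in $\Fp^P$, where $0\le i_1,l_1<p$:
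\begin{align*}
(u_{a,l_1})&\longmapsto\Big(\sum_{l_1}y_{ab}^{\,l_1}u_{a,l_1}\Big)_{a\ne b},\\
(u_{ab})&\longmapsto(\Theta_{ab}u_{ab})_{a\ne b},\\
(u_{ab})&\longmapsto\Big(\sum_{a\ne b}x_{ab}^{\,i_1}u_{ab}\Big)_{b,i_1}.
\end{align*}
The first and third are direct sums of Vandermonde maps with $p$ distinct nodes. Hence all three are invertible.

For a neighbor, let $(a,Q+l_0)$ be the inserted column. Since $y_{ab}^{\,p}=y_{ab}$, this column of $\Lambda$ equals the column $(a,P+l_0)$. The latter has degree less than $2P\le Q-P$, so it was not removed.
\end{proof}

\subsection{Computing the Determinant}

For $2\le j\le p+2$, put $k_j=\kappa+1+j(Q-P)$. Our assumptions give
\begin{align}
2Q-3P\le k_2\le2Q-P,\qquad 2Q+P\le k_j<(p+1)Q\quad(3\le j\le p+2).\label{ranges}
\end{align}
This is where $p\ge5$ is needed. Define the positive integers
\begin{align*}
c_2=pk_2-(p+1)Q,\qquad c_j=(p+1)Q-k_j\quad(3\le j\le p+2),
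\end{align*}
and the polynomial
\begin{align*}
\Phi(t)=\prod_{j=2}^{p+2}(t-j)^{c_j}.
\end{align*}
Its degree is
\begin{align}
(p^2-1)Q-\sum_{j=3}^{p+2}(k_j-k_2)=(p^2-1)Q-\frac{p(p+1)}{2}(Q-P)=\frac{(p^2-1)Q}{2}.\label{degPhi}
\end{align}

\begin{lemma}\label{rank}
Let $2\le j\le p+2$. Consider any set of columns of $G(j)$ of degree less than $Q+P$. Its rank is at most $k_j$ plus the number of these columns whose degree is at least $k_j-Q$.
\end{lemma}

\begin{proof}
By (\ref{ranges}), all the degrees are less than $k_j$. The group $\mathrm{SL}_2(\Zp)$ acts on the polynomials of degree less than $k_j$ by the formula of Definition 1, with the exponent $k_j-1$ in place of $\kappa$. In terms of this action, $G(j)$ sends a tuple of polynomials $(f_a)$ to the tuple with entries
\begin{align*}
\sum_{a\ne b}f_a|\sigma^{ab}=\Big(\sum_{a=0}^pf_a|\tau_a\Big)\Big|\,\tau_b^{-1}s\ -\ f_b|s\pmod{z^Q}.
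\end{align*}
The first term factors through a space of dimension $k_j$. In the second, $z^l|s=\pm z^{k_j-1-l}$, and this vanishes modulo $z^Q$ unless $l\ge k_j-Q$.
\end{proof}

\begin{lemma}\label{det}
Let $J$ be $J_0$ or a neighbor. Then $\det G_J(t)=\Phi(t)h_J(t)$ for some $h_J\in\Zp\langle t\rangle$. The value $h_J(0)$ is a unit for $J=J_0$, and is divisible by $p$ for every neighbor.
\end{lemma}

\begin{proof}
We apply Lemma \ref{rank}. For $j\ge3$, no column has degree at least $k_j-Q$, by (\ref{ranges}). So $G_J(j)$ has corank at least $c_j$.

For $j=2$, the number of such columns in $J_0$ is $(p+1)(2Q-k_2)$. It is the same for a neighbor, because $k_2-Q\le Q-P$. So $G_J(2)$ has corank at least
\begin{align*}
(p+1)Q-k_2-(p+1)(2Q-k_2)=c_2.
\end{align*}
Thus $\det G_J(t)$ vanishes to order at least $c_j$ at each $t=j$. Division by the monic polynomial $\Phi$ gives $h_J\in\Zp\langle t\rangle$.

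By Lemma \ref{degree}, the reduction of $\det G_J(t)$ modulo $p$ has degree at most
\begin{align*}
(p+1)\sum_{i=0}^{Q-1}\left\lfloor\frac iP\right\rfloor=\frac{(p^2-1)Q}{2},
\end{align*}
and its coefficient in that degree is a unit times $\det\Lambda_J$. By (\ref{degPhi}), this bound is exactly the degree of $\Phi$. Hence $h_J$ reduces to a constant, which is a unit times $\det\Lambda_J$. We conclude by Lemma \ref{vandermonde}.
\end{proof}

\subsection{Proof of Theorem \ref{trunc}}

The only multiple of $p$ among $2,\dots,p+2$ is $p$ itself. Lemma \ref{det} therefore gives
\begin{align}
\val(\det G_{--})=\val(\Phi(0))=c_p=(p+1)Q-k_p.\label{valdet}
\end{align}
In particular, $G_{--}$ is invertible.

The entries of $G(t)$ lie in $\Zp\langle t\rangle$, so $G(0)\equiv G(p)\pmod p$. By Lemma \ref{rank} and (\ref{ranges}), the columns of $G(0)$ of degree less than $Q+P$ have rank at most $k_p$ modulo $p$. Hence at least $c_p$ elementary divisors of $G_{--}$ are divisible by $p$. By (\ref{valdet}), exactly $c_p$ of them have valuation 1, and the others are units. This proves Part 1.

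It also shows that $G_{--}$ has rank exactly $k_p$ modulo $p$. Every column of $G_{-+}$ of degree less than $Q+P$ is therefore of the form $G_{--}u+pv$, with $u$ and $v$ integral. The corresponding column of $Y$ is $u+pG_{--}^{-1}v$, which is integral. This proves Part 2.

Finally, by Cramer's rule, each entry of $Y$ in Part 3 equals
\begin{align*}
\pm\frac{\det G_J(0)}{\det G_{J_0}(0)}=\pm\frac{h_J(0)}{h_{J_0}(0)}
\end{align*}
for a neighbor $J$. By Lemma \ref{det}, it lies in $p\Zp$. \qed

\end{document}
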